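\documentclass[notitlepage,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Id}{{\rm Id}}
\renewcommand{\div}{{\rm div}\,}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\def\d{\partial}
\def\s{\sigma}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}

\begin{document}
\title[Blow-up with bounded vorticity]
{BLOW-UP WITH BOUNDED VORTICITY FOR THE DENSITY-DEPENDENT EULER EQUATIONS}
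\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Beale--Kato--Majda criterion fails for the density-dependent
incompressible Euler equations. In every dimension $N\geq2$, we construct a smooth
finite energy solution on $\R^N$, without force and without vacuum, which blows up in
finite time although its vorticity remains bounded and equicontinuous. The density and
the pressure gradient remain bounded in every H\"older space of exponent less than one.

In the last part of the paper, we find the threshold for continuation criteria based on
the vorticity: a bound in $L^1_T(B^0_{\infty,r})$ prevents blow-up if and only if $r=1$.
\end{abstract}

\maketitle

\section{Introduction and main results}

We are concerned with the breakdown of smooth solutions to the
\emph{density-dependent incompressible Euler equations}
\begin{equation}\label{eq:E}
\left\{\begin{array}{l}
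\d_t\rho+u\cdot\nabla \rho=0,\\[1ex]
\rho(\d_tu+u\cdot\nabla u)+\nabla\Pi=0,\\[1ex]
\div u=0,
\end{array}\right.
\end{equation}
in $\R^N$, $N\geq2$. The unknowns are the density $\rho$, the velocity $u$ and the
pressure $\Pi$. By a \emph{smooth solution} on $[0,T^*[$ we mean a solution such that
$\rho$ is bounded away from zero and, for all $m$,
$$
\rho-1,\ u\in\cC^1([0,T^*[;H^m),\qquad \nabla\Pi\in\cC([0,T^*[;H^m).
$$

If the density is constant, the theorem of Beale, Kato and Majda \cite{BKM} says that a
smooth solution continues beyond a finite time $T^*$ as soon as its vorticity $\Omega$
satisfies
\begin{equation}\label{eq:BKM}
\int_0^{T^*}\|\Omega\|_{L^\infty}\,dt<\infty.
\end{equation}
Our aim is to decide whether this remains true for variable density.

The local theory for \eqref{eq:E} goes back to Beir\~ao da Veiga and Valli \cite{BV}. It
was developed in Besov spaces by Danchin \cite{D} and by Danchin and Fanelli \cite{DF}.
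Theorem 2 of \cite{DF} gives continuation in $B^s_{\infty,r}$ under the condition
\begin{equation}\label{eq:DF}
\int_0^{T^*}\bigl(\|\nabla u\|_{L^\infty}+\|\nabla\Pi\|_{B^{s-1}_{\infty,r}}\bigr)\,dt<\infty.
\end{equation}
Bae, Lee and Shin \cite{BLS} then removed the pressure (see also \cite[Prop. 1.2]{F}): a
smooth solution continues beyond a finite time $T^*$ whenever
\begin{equation}\label{eq:BLS}
\int_0^{T^*}\|\nabla u\|_{L^\infty}\,dt<\infty.
\end{equation}
For $N=2$, Fanelli \cite{F} showed that one only has to control the derivative of $u$
along $\nabla^\perp\rho$, and Pan \cite{P} obtained a conditional criterion involving
$\curl(\rho u)$. Whether \eqref{eq:BKM} is sufficient is recorded in \cite{F} as unknown.

Singularities for \eqref{eq:E} have been found only recently. C\'ordoba,
La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM} obtained blow-up of the vorticity in
dimension two with source terms. Deng, Luo, Shao and Yin \cite{DLSY} treated the unforced
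two-dimensional system with smooth data, and axisymmetric flows are considered in
\cite{X1}. We know of no earlier smooth solution of \eqref{eq:E} which blows up while
\eqref{eq:BKM} holds. (For constant density, blow-up with bounded vorticity is obtained
in \cite{X2}, necessarily for data too rough for \cite{BKM} to apply.)

\medbreak
We shall use the following notation.
\begin{itemize}
\item The Jacobian matrix is $(\nabla u)_{ij}=\d_ju_i$, and
$\Omega=\nabla u-(\nabla u)^T$. For two vectors, $v\wedge w=v\otimes w-w\otimes v$.
Matrices are measured in operator norm.
\item $H^\infty$ is the intersection of the spaces $H^m$, and $B^s_{p,r}$ is the
nonhomogeneous Besov space, see \cite{BCD}.
\item For $\beta>0$ we set
$[f]_\beta:=\sup_{x\neq x'}|f(x)-f(x')|\,\log^\beta\bigl(e+|x-x'|^{-1}\bigr)$.
\end{itemize}

\medbreak
Our main result is that even a small uniform bound on the vorticity does not prevent
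blow-up.

\begin{thm}\label{th:main}
Let $N\geq2$ and $\eta>0$. There exists a smooth solution of \eqref{eq:E} on
$[0,1[\times\R^N$ such that $|\rho-1|\leq\eta$,
\begin{equation}\label{eq:main}
\sup_{0\leq t<1}\|\Omega(t)\|_{L^\infty}\leq\eta,\qquad
\int_0^1\|\nabla\rho\wedge\nabla\Pi\|_{L^\infty}\,dt\leq\eta,
\end{equation}
and
$$
\lim_{t\to1}\|\nabla\rho(t)\|_{L^\infty}=\infty.
$$
All the entries of $\nabla u$ other than $\d_1u_1$ and $\d_2u_2$ are bounded on
$[0,1[\times\R^N$.
\end{thm}

This solution keeps more regularity up to the singular time.

\begin{thm}\label{th:reg}
The solution of Theorem \ref{th:main} may be chosen so that:
\begin{itemize}
\item $\rho$ and $\nabla\Pi$ belong to $L^\infty([0,1[;C^{0,\alpha})$ for all $\alpha<1$;
\item $\sup_{t<1}[\Omega(t)]_\beta<\infty$ for all $\beta<1/11$;
\item $\int_0^1[\Omega(t)]_\beta\,dt<\infty$ for all $\beta<1$.
\end{itemize}
\end{thm}

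The range $\beta<1$ in the last item is sharp up to the endpoint, and we get a complete
answer in the scale $B^0_{\infty,r}$.

\begin{cor}\label{c:sharp}
Let $N\geq2$ and $r\in[1,\infty]$. The condition
$$
\int_0^{T^*}\bigl(\|\Omega\|_{L^\infty}+\|\Omega\|_{B^0_{\infty,r}}\bigr)\,dt<\infty
$$
implies continuation beyond $T^*<\infty$ for all smooth solutions of \eqref{eq:E} if and
only if $r=1$. The condition $\int_0^{T^*}[\Omega]_\beta\,dt<\infty$ implies continuation
if $\beta>1$, and does not if $\beta<1$.
\end{cor}

\begin{rem}\label{r:DF}
Theorem 2 of \cite{DF} also asserts that $\nabla u$ may be replaced by $\Omega$ in
\eqref{eq:DF} if $s>1$. Theorems \ref{th:main} and \ref{th:reg} show that this additional
assertion is false for $1<s<2$. Criterion \eqref{eq:DF} itself is not affected. We locate
the gap in Section \ref{s:cont}.
\end{rem}

Let us describe the mechanism. The singularity forms on a particle whose acceleration,
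which plays the role of gravity, has a \emph{simple zero} at the blow-up time $T$. Suppose
that near this particle $\nabla\rho$ is parallel to the acceleration and has size about
$\tau^{-3}$, with $\tau$ small. The Rayleigh--Taylor growth rate is then
$\tau^{-3/2}(T-t)^{1/2}$. Its time integral is much larger than $\tau^{-11/10}$, so that a
very small smooth change of the data can produce about $\tau^{-11/10}$ nested convection
cells, at well separated scales. Each cell ends up with vorticity and strain of size about
$\tau^{1/10}$. The vorticities do not add up, because each of them vanishes at the common
center. The strains do add up, to a little more than $\tau^{-1}$. In a time a little longer
than $\tau$, they multiply $\nabla\rho$ by a large power of $\tau^{-1}$, and we may start
again with a much smaller~$\tau$. The vanishing of the acceleration makes the growth rate
much larger while the cells are being prepared than while they act. This is what keeps
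the vorticity bounded.

The main difficulty is to turn this picture into an exact solution. The ratio of two
consecutive scales can only be a power of $\tau$, so the error made in adding a cell is
only polynomially small. This error is exposed to the much stronger instability created by
the cells themselves. Yet it has to be removed by an exponentially small change of the
data. We do so by means of a Carleman estimate in time for the linearized Lagrangian
equations, whose hypotheses are pointwise and involve no length scale.

Several ideas come from earlier work. The amplification of each layer by the previous ones
is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see also \cite{AB}. Removing the force
by working with a sequence of exact solutions whose data converge was done for the
homogeneous equations in \cite{O} (see also \cite{ABC}). Lemma \ref{l:dir} below plays the
part of the one-sided bound on the pressure Hessian in \cite{O}, a condition which goes
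back to Brenier \cite{Br}. The accumulation of strain over many scales at bounded
vorticity is the phenomenon of \cite{BC,BL}, and the Rayleigh--Taylor instability was used
to produce singularities in \cite{EP}. Expanding in powers of a growing mode \cite{G},
treating a phase as an extra variable, and deducing solvability from a Carleman estimate
\cite{H} are classical devices. We use no theorem from the papers on blow-up.

\medbreak
Section \ref{s:tools} introduces the Lagrangian framework. In Section \ref{s:lin} we study
the linearized system and show how to correct an approximate solution. A single cell is
constructed in Section \ref{s:cell}. Theorem \ref{th:main} is proved in Section
\ref{s:proof}, and Theorem \ref{th:reg} and its corollary in Section \ref{s:cont}.

\section{Tools}\label{s:tools}

\subsection{Lagrangian formulation}

A \emph{configuration} is a pair $(\vr,X)$, where $\vr=\vr(y)$ is a positive function and
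$X=X(t,y)\in\R^N$. Dots denote time derivatives, and we set
$$
F:=\nabla X,\quad \Lambda:=\dot FF^{-1},\quad \Gamma:=F^{-T}\nabla\vr,\quad
B:=\nabla(\vr\ddot X)=\vr\ddot F+\ddot X\otimes\nabla\vr.
$$
We call $(\vr,X)$ a \emph{solution} if
\begin{equation}\label{eq:L}
\det F=1,\qquad \curl(\vr F^T\ddot X)=0,
\end{equation}
where $\curl$ is the antisymmetrized gradient. Assume moreover that $\vr-1\in H^\infty$
and that $X-y$ is $\cC^3$ in time with values in $H^\infty$. Then $X(t)$ is a proper local
diffeomorphism of $\R^N$, hence a diffeomorphism, and
\begin{equation}\label{eq:eul}
\rho:=\vr\circ X^{-1},\qquad u:=\dot X\circ X^{-1},\qquad
\nabla\Pi:=-(\vr\ddot X)\circ X^{-1}
\end{equation}
is a smooth solution of \eqref{eq:E}, with $\nabla u\circ X=\Lambda$ and
$\nabla\rho\circ X=\Gamma$.

All our configurations are \emph{symmetric}: for each $i\neq2$, the reflection
$y_i\mapsto-y_i$ leaves $\vr$ invariant and commutes with $X(t)$. We may therefore write
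$$
F(t,0)=\diag(a_1(t),\dots,a_N(t)),\qquad \ddot X(t,0)=g(t)e_2,\qquad \nabla\vr(0)=G_0e_2.
$$
The $a_i$ will always be positive. With $\sS:=\diag(1,-1,0,\dots,0)$, we define
\begin{equation}\label{eq:D}
\cE:=\bigl|\,|\Gamma|\ddot X-g\Gamma\,\bigr|,\qquad
\cD:=\sup_{t,y}\,\dist(\Lambda,\R_+\sS)+\int\sup_y\cE\,dt.
\end{equation}
Let $n:=\Gamma/|\Gamma|$ (and $n:=0$ if $\Gamma=0$). Then
\begin{equation}\label{eq:split}
|\Lambda-\Lambda^T|\leq2\cD,\qquad
\bigl|\ddot X\otimes\Gamma-g|\Gamma|\,n\otimes n\bigr|\leq\cE,\qquad
|\ddot X\wedge\Gamma|\leq2\cE.
\end{equation}
Thus $\cD$ controls both quantities in \eqref{eq:main}.

\subsection{Fast variables}

Given $\delta,\ell\in\,]0,1]$ and $k_1,k_2>0$, we consider functions of
$(z,\theta)\in\R^N\times\T^2$, with $\T=\R/2\pi\mathbb Z$, and the operator
$$
D:=\delta\nabla_z+D_\theta,\qquad D_\theta:=(k_1\d_{\theta_1},k_2\d_{\theta_2},0,\dots,0).
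$$
The \emph{restriction} of such a function is the function of $y$ obtained by setting
$z=\delta y/\ell$ and $\theta_i=k_iy_i/\ell$. Under restriction, $\ell^{-1}D$ becomes
$\nabla_y$.

A \emph{lifted configuration} is a pair $(\vr,X)$ depending on $(z,\theta)$ instead of
$y$. All the above notation applies to it with $\nabla:=\ell^{-1}D$. The reflections act
on $z$, and the first one also changes the sign of $\theta_1$. The restriction of a lifted
solution is a solution.

When $X$ is replaced by $X+\ell Z$, the two expressions in \eqref{eq:L} become
\begin{equation}\label{eq:pert}
\det F+D\cdot V_2(Z)\qquad\hbox{and}\qquad \curl(\vr F^T\ddot X)+D\wedge V_1(Z),
\end{equation}
where $D\wedge{}=\ell\curl$ and
$$
V_1(Z):=\vr(F+DZ)^T\ddot Z-B^TZ,\qquad V_2(Z):=\int_0^1\adj(F+\lambda DZ)Z\,d\lambda.
$$
This follows from Piola's identity and from
$\vr\,(DZ)^T\ddot X=D(\vr\ddot X\cdot Z)-\ell B^TZ$.

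Let $\cP$ be the orthogonal projector of $L^2(\R^N\times\T^2)^N$ onto
$\cH:=\{v:\ D\cdot v=0\}$, and let $\cQ:=\Id-\cP$. These are Fourier multipliers, and $\cP$
annihilates $D$-gradients. In every Sobolev norm, uniformly in $\delta,k_1,k_2$,
\begin{equation}\label{eq:hodge}
\|D\cP V\|\leq C\|D\wedge V\|,\qquad \|D\cQ V\|\leq C\|D\cdot V\|.
\end{equation}

\subsection{A homogeneous flow}

\begin{lem}\label{l:hom}
There exist $t_1,r_\flat\in\,]0,1]$ and a symmetric solution $(1,X^\flat)$ on $[-t_1,t_1]$
such that $X^\flat(0,y)=y$, $g(0)=0$ and $\dot g(0)=-1$. The map $X^\flat-y$ is smooth in
time with values in $H^\infty$, and it extends holomorphically to $|{\rm Im}\,y|<r_\flat$,
where it is bounded together with each of its derivatives.
\end{lem}

\begin{proof}
Consider the data $u^\nu_0=(-\d_2\psi,\d_1\psi,0,\dots,0)$ with
$\psi=e^{-\nu|x|^2}\sin x_1\sin x_2$. For $\nu=0$ this is a steady periodic flow. On the
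$x_2$ axis its acceleration is $\sin x_2\cos x_2\,e_2$, which changes sign at $x_2=\pi/2$
and has material derivative $-e_2$ there.

For constant density, $\nabla\Pi$ and $\d_tu$ are obtained from $u\otimes u$ by Fourier
multipliers whose symbols are continuous and homogeneous of degree one. As $\nu\to0$, the
Fourier transform of $u_0^\nu$ converges to that of $u_0^0$, which is a finite sum of Dirac
masses, with uniformly bounded moments. Hence the acceleration and its material derivative
at time $0$ converge locally uniformly. For a small $\nu>0$, there is thus a point of the
axis where the first vanishes and the second is a negative multiple of $e_2$. A translation
and a dilation in space give $g(0)=0$ and $\dot g(0)=-1$.

Finally, we use the classical persistence of analyticity (see e.g. \cite{BB}): if
$e^{r|\xi|}\widehat u_0\in L^2$ for some $r>0$, then the solution has the same property,
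with a smaller $r$, uniformly on a short time interval. Its flow has the stated regularity
in a thinner strip.
\end{proof}

We fix this flow, and set $C_0:=1+\sup|\Lambda|+2\sup|g/a_2|$, computed for $X^\flat$.
This number depends only on $N$. We then fix $t_0\in\,]0,t_1]$ such that $C_0t_0$ is small
enough in terms of $N$ and $\eta$.

\subsection{Conventions}

{}From now on $\tau>0$ is a small parameter, and
$$
L:=\log(1/\tau).
$$
A time $T\geq t_0/4$ being given, we put
$$
T^+:=T+\tau^{100},\qquad I:=[T-\tau^{1/10},T^+],\qquad \s:=(t-T)/\tau,
$$
and we assume that $T^+\leq t_0$. Primes denote derivatives in $\s$. We regard functions on
$I$ as functions of $t$ or of $\s\in[-\tau^{-9/10},\tau^{99}]$, as convenient.

The letter $C$, \emph{also when it occurs in an exponent}, denotes constants depending only
on $N$. So do $c_0$, $C_1$ and $C_2$ below. A large integer $J$ will be chosen after all of
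them. Constants that may depend on $J$ are written $C_J$, and $L^{O(1)}$ stands for
$L^{C_J}$. All statements are for $\tau$ small enough in terms of $N$, $J$ and $t_0$.
Holomorphic extensions are understood to be continuous in time.

\section{The linearized system}\label{s:lin}

In this section $(\vr,X)$ is a symmetric lifted configuration on $[0,T^+]$, not necessarily
a solution, and $k_1,k_2\leq\tau^{-10}$. A constant $C_1\geq1$ is given. We make three
assumptions.
\begin{itemize}
\item[(H1)] $1/2\leq\vr\leq2$ and $\det F\geq1/2$. The functions $\vr$, $B$, $\dot B$ and
$\d_t^kF$ ($k\leq3$) extend holomorphically to $|{\rm Im}(z,\theta)|<2\tau^4$, where they
are bounded by $\tau^{-100}$.
\item[(H2)] $|g(T)|\leq\tau^{100}$, $|\dot g+1|\leq10^{-3}$, $|\Gamma|\leq\tau^{-90}$,
$\cE\leq\tau^{-1}$ and $\cD\leq C_0$.
\item[(H3)] For $t\in I$ we have $|\tau\Lambda-S\sS|\leq2\tau^{11/12}$, for some function
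$S(t,z,\theta)$ with values in $[0,C_1L^{1/3}]$. Wherever $S>0$,
$$
\s\geq-C_1L^{2/3},\qquad \Gamma_2\geq\tfrac12\tau^{-3}L^2,\qquad
|\Gamma-\Gamma_2e_2|\leq\tau\Gamma_2.
$$
\end{itemize}

Linearizing $\cP V_1$ in the direction $Z=Fv$, with $v(t)\in\cH$, gives the operator
$$
\cL v:=\cP\bigl[\vr F^T\d_t^2(Fv)-B^TFv\bigr]=M_2\ddot v+M_1\dot v+M_0v.
$$
By (H1), the $M_i$ are bounded operators on $\cH$, of class $\cC^{i+1}$ in time with norm at
most $\tau^{-C}$, and $\|M_2^{-1}\|\leq\tau^{-C}$. Since
$B=\vr\ddot F+\ddot X\otimes\nabla\vr$, the formal adjoint is
\begin{equation}\label{eq:adj}
\cL^*v=\cP\bigl[\d_t(\cM\dot v)+\vr F^T(\Lambda-\Lambda^T)F\dot v
-F^T(\ddot X\otimes\Gamma)Fv\bigr],\qquad \cM:=\vr F^TF.
\end{equation}

\subsection{A priori estimates}

The first estimate holds on the whole time interval and has no weight.

\begin{lem}\label{l:dir}
For all $v\in H^1_0([0,T^+];\cH)$,
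$$
-\int_0^{T^+}\langle\cL^*v,v\rangle\,dt\geq\frac14\int_0^{T^+}\|F\dot v\|_{L^2}^2\,dt.
$$
\end{lem}

\begin{proof}
Fix $(z,\theta)$ and let $\zeta=Fv$, so that $\dot\zeta=\Lambda\zeta+F\dot v$. The matrix
$\Lambda$ is within $C_0$ of a nonnegative multiple of $\sS$. That multiple has a favorable
sign if we integrate $\zeta_1$ backward from $T^+$ and the other components forward from
$0$. Hence $\sup_t|\zeta|\leq CC_0t_0\sup_t|\zeta|+C\int|F\dot v|\,dt$, and so
$$
\sup_t|\zeta|^2\leq Ct_0\int|F\dot v|^2\,dt.
$$
By (H2) we have $g|\Gamma|\geq-1$. In view of \eqref{eq:split} and \eqref{eq:adj}, the
quantity to be estimated is at least
$$
\iint\Bigl(\tfrac12|F\dot v|^2-4C_0|F\dot v||\zeta|-(1+\cE)|\zeta|^2\Bigr)
\geq\bigl(\tfrac12-CC_0t_0\bigr)\iint|F\dot v|^2.
$$
The lemma follows, as $C_0t_0$ is small.
\end{proof}

We come to the Carleman estimate. On $I$, define
$$
d:=L^{2/3}-\s,\qquad \kappa:=6C_1L^{1/6}d^{1/4},\qquad w'=\kappa w,\quad w|_{t=T^+}=1.
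$$
We extend $w$ continuously to $[0,T-\tau^{1/10}]$ by a constant $w_-$. Integrating $\kappa$,
we get
\begin{equation}\label{eq:w}
w_-\leq\exp(-\tau^{-9/8}),\qquad\hbox{and}\qquad
w\geq\exp(-5C_1L^{1/6}d^{5/4})\ \hbox{ on }I.
\end{equation}

\begin{lem}\label{l:carl}
For all $v\in H^2_0(I;\cH)$ we have
$\|wv\|_{L^2(I;\cH)}\leq\tau^{-C}\|w\cL^*v\|_{L^2(I;\cH)}$.
\end{lem}

\begin{proof}
We use the variable $\s$. Set $\gamma=g/\tau$, $\tilde v=wv$, $\zeta=F\tilde v$,
$\xi=F\tilde v'$ and $\zeta^\flat=(\zeta_1,\zeta_2)$. Since $d\leq2\tau^{-9/10}$,
Assumptions (H2) and (H3) give, as $\tau\to0$,
\begin{equation}\label{eq:o1}
\tau\Lambda=S\sS+o(1)/d,\qquad \tau^2\cE=o(1)/d.
\end{equation}
Introduce the symmetric matrix $\cN:=\tau^3\gamma|\Gamma|^{-1}\nabla\vr\otimes\nabla\vr$
(zero where $\nabla\vr=0$). It satisfies
$\cN\tilde v\cdot\tilde v=\tau^3\gamma|\Gamma|(n\cdot\zeta)^2$, and depends on time only
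through the scalar $\gamma/|\Gamma|$. By \eqref{eq:split}, \eqref{eq:adj} and
\eqref{eq:o1},
$$
\tau^2w\cL^*v=\cP[Y+F^TE],\qquad |E|\leq\frac{o(1)}d\bigl(|\xi|+\kappa|\zeta|\bigr),
$$
with
$$
Y:=(\cM\tilde v')'-2\kappa\cM\tilde v'-(\kappa\cM)'\tilde v+(\kappa^2\cM-\cN)\tilde v.
$$
We take the scalar product with $-b\tilde v'$, where $b:=d^{-3/4}$. As $\tilde v'$ is
$\cH$-valued, $\cP$ may be dropped. Integration by parts in time yields
\begin{multline}\label{eq:ipp}
-\iint bY\cdot\tilde v'=\iint\Bigl(2\kappa b\,\cM\tilde v'\cdot\tilde v'
+\tfrac12(b'\cM-b\cM')\tilde v'\cdot\tilde v'\\
+b(\kappa\cM)'\tilde v\cdot\tilde v'
+\tfrac12\bigl(b(\kappa^2\cM-\cN)\bigr)'\tilde v\cdot\tilde v\Bigr).
\end{multline}

Let us start with the last term. We have $b'/b=3/(4d)$, $\kappa'/\kappa=-1/(4d)$,
$\cM'=\tau\vr F^T(\Lambda+\Lambda^T)F$ and $|\Gamma|'=-\tau|\Gamma|\,n\cdot\Lambda n$.
Hence this term equals $bQ/2$, where
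$$
Q=\vr\kappa^2\Bigl(\frac{|\zeta|^2}{4d}+2\tau\zeta\cdot\Lambda\zeta\Bigr)
+\tau^3|\Gamma|(n\cdot\zeta)^2\Bigl(-\gamma'-\frac{3\gamma}{4d}-\gamma\tau\,n\cdot\Lambda n\Bigr).
$$
Now $-3\tau^{99}\leq\gamma\leq1.01\,d$ by (H2), and
$-o(1)/d\leq-\tau\,n\cdot\Lambda n\leq L$ by (H3). So the last parenthesis is at least
$1/5$. Where $S>0$, we have $|n-e_2|\leq2\tau$, whence
$$
\zeta\cdot\sS\zeta=|\zeta^\flat|^2-2\zeta_2^2
\geq|\zeta^\flat|^2-4(n\cdot\zeta)^2-16\tau^2|\zeta|^2.
$$
At such points $\kappa^2S\leq CL$, whereas $\tau^3|\Gamma|\geq L^2/2$. The negative
multiple of $(n\cdot\zeta)^2$ is therefore absorbed, and everywhere
$$
Q\geq\vr\kappa^2\Bigl(\frac{|\zeta|^2}{5d}+2S|\zeta^\flat|^2\Bigr).
$$

The first term in \eqref{eq:ipp} is $2\kappa b\vr|\xi|^2$, and the second is at least
$-b\vr(S+1/d)|\xi|^2$. The third is bounded in absolute value by
$$
b\vr\kappa\Bigl(2S|\zeta^\flat|+\frac{|\zeta|}{3d}\Bigr)|\xi|
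\leq b\vr\kappa^2\Bigl(S|\zeta^\flat|^2+\frac{|\zeta|^2}{20d}\Bigr)
+b\vr\Bigl(S+\frac1d\Bigr)|\xi|^2.
$$
Since $\kappa\geq2S+2/d$, we end up with
$$
-\iint bY\cdot\tilde v'\geq\iint b\vr\Bigl(\kappa|\xi|^2+\frac{\kappa^2|\zeta|^2}{20d}\Bigr).
$$
The term $\iint b|E||\xi|$ is $o(1)$ times the right-hand side. We conclude by the
Cauchy--Schwarz inequality, because $b^{\pm1}$, $d$ and $|F^{-1}|$ are at most $\tau^{-C}$.
\end{proof}

\subsection{Existence of a right inverse}

For a function $f$ which extends holomorphically in $(z,\theta)$, we set
$$
\|f\|_{k,\nu}:=\sup_{h\in\R^{N+2},\,|h|<\nu}\ \sup_{0\leq t\leq T^+}\ \frac1{w(t)}
\sum_{m\leq k}\bigl\|(\d_t^mf,D\d_t^mf)(t,\cdot+ih)\bigr\|_{H^{N+1}(\R^N\times\T^2)}.
$$
Note that $H^{N+1}(\R^N\times\T^2)$ is an algebra of bounded functions, and that $w\leq1$.

\begin{lem}\label{l:inv}
There exist $\nu=\tau^C\leq\tau^5$ and a linear right inverse $\cR$ of $\cL$, which
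preserves real and symmetric fields, such that
$\|\cR f\|_{3,\nu}\leq\tau^{-C}\|f\|_{1,\nu}$ for all $\cH$-valued~$f$.
\end{lem}

\begin{proof}
Let $H^k_w$ be the Hilbert space of $\cH$-valued functions on $[0,T^+]$ such that
$w^{-1}\d_t^mf\in L^2$ for $m\leq k$. Let $\cC^k_w$ be its analogue with the supremum norm
in time.

\smallbreak
\emph{First step: $\cL$ maps $H^2_w$ onto $H^0_w$.} Let $f$ have norm one in $H_w^0$. By
Lemma \ref{l:carl} and the Hahn--Banach theorem, there is a distributional solution $v_1$ of
$\cL v_1=f$ in the interior of $I$, with $\|v_1/w\|_{L^2}\leq\tau^{-C}$. This is an ordinary
differential equation in $\cH$, so $v_1$ is $H^2$ in time. On intervals of length $\tau^2$
the weight varies by a factor at most $2$. Using the equation and interpolating on such
intervals, we get the same bound for $\dot v_1/w$ and $\ddot v_1/w$.

Let $\chi$ be a cut-off which vanishes for $t\leq T-\tau^{1/10}$ and equals one for
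$t\geq T-\tau^{1/10}+\tau^2$. The function $f-\cL(\chi v_1)$ is supported where
$w\leq2w_-$, so its unweighted $L^2$ norm is at most $\tau^{-C}w_-$. By Lemma \ref{l:dir},
the Lax--Milgram theorem and the equation, it equals $\cL v_2$ with
$\|v_2\|_{H^2([0,T^+];\cH)}\leq\tau^{-C}w_-$. As $w\geq w_-$, the function
$v=\chi v_1+v_2$ solves $\cL v=f$ and satisfies $\|v\|_{H^2_w}\leq\tau^{-C}$.

\smallbreak
\emph{Second step: regularity.} Let $\cL^\dagger$ be the Hilbert space adjoint of
$\cL:H^2_w\to H^0_w$. The first step means that $\cL\cL^\dagger\geq\tau^C$. We set
$\cR:=\cL^\dagger(\cL\cL^\dagger)^{-1}$. Like $\cL$, it commutes with the reflections and
with complex conjugation.

For $h\in\mathbb C^{N+2}$ with $|{\rm Im}\,h|<\tau^4$, let $\cL_h$ be the operator $\cL$
with coefficients evaluated at $(z,\theta)+h$. Both $\cL_h$ and $(\cL_{\bar h})^\dagger$
are holomorphic in $h$ and bounded by $\tau^{-C}$. For real $h$ they are the conjugates of
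$\cL$ and $\cL^\dagger$ by a translation, which is unitary. By Cauchy's inequalities and a
Neumann series,
$$
\cR_h:=(\cL_{\bar h})^\dagger\bigl(\cL_h(\cL_{\bar h})^\dagger\bigr)^{-1}
$$
is a holomorphic right inverse of $\cL_h$, bounded by $\tau^{-C}$, in a strip
$|{\rm Im}\,h|<2\nu$ with $\nu=\tau^C$. For the same reason, the leading coefficient of
$\cL_h$ has an inverse bounded by $\tau^{-C}$ there. Since $H^2_w\hookrightarrow\cC^1_w$
with norm at most $\tau^{-C}$, the differential equation shows that $\cR_h$ is holomorphic
and bounded by $\tau^{-C}$ from $\cC^1_w$ to $\cC^3_w$.

For real $h$ we have $(\cR f)(\cdot+h)=\cR_h[f(\cdot+h)]$. This identity provides the
holomorphic extension of $\cR f$. Space derivatives, including $D$, are derivatives in $h$.
So the estimate follows from Leibniz's rule and Cauchy's inequalities for $\cR_h$.
\end{proof}

\subsection{Correction of an approximate solution}

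\begin{prop}\label{p:corr}
There exists $C_2$ with the following property. Assume {\rm(H1)--(H3)}, and that
$$
\curl(\vr F^T\ddot X)=D\wedge f_1,\qquad \det F-1=D\cdot f_2,
$$
for some real symmetric fields $f_1=\cP f_1$ and $f_2=\cQ f_2$ such that
$$
\mathfrak r:=\|f_1\|_{1,\tau^4}+\|f_2\|_{3,\tau^4}\leq\tau^{C_2}.
$$
Then there is a real symmetric $Z$ such that $(\vr,X+\ell Z)$ is a lifted solution and
$\|Z\|_{3,\tau^{C_2}}\leq\tau^{-C_2}\mathfrak r$.
\end{prop}

\begin{proof}
By \eqref{eq:pert}, it suffices to solve $\cP V_1(Z)=-f_1$ and $\cQ V_2(Z)=-f_2$. We look
for $Z=F(v+\psi)$ with $v=\cP v$ and $\psi=\cQ\psi$. Both equations hold if
\begin{align*}
\psi&=-f_2-\cQ\bigl[(\det F-1)(v+\psi)+V_2(Z)-\adj(F)Z\bigr],\\
v&=-\cR\Bigl(f_1+\cP\bigl[\vr F^T\d_t^2(F\psi)-B^TF\psi+\vr(DZ)^T\ddot Z\bigr]\Bigr).
\end{align*}
Take $\nu$ from Lemma \ref{l:inv}. By Cauchy's inequalities, multiplication by the
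coefficients costs at most $\tau^{-C}$ in the norms $\|\cdot\|_{k,\nu}$ that are involved.
Multiplication by $\det F-1=D\cdot f_2$ costs at most $\tau^{-C}\mathfrak r$.

The nonlinear terms lose no derivative. Indeed, up to sign, the $D$-curl of
$\vr(DZ)^T\ddot Z$ is $\sum_iD(\vr\ddot Z_i)\wedge DZ_i$. The $D$-divergence of
$V_2(Z)-\adj(F)Z$ is the part of $\det(F+DZ)$ of degree at least two in $DZ$. Hence, by
\eqref{eq:hodge},
$$
\|\cP[\vr(DZ)^T\ddot Z]\|_{1,\nu}+\|\cQ[V_2(Z)-\adj(F)Z]\|_{3,\nu}\leq\tau^{-C}\|Z\|_{3,\nu}^2
$$
if $\|Z\|_{3,\nu}\leq1$, with the corresponding bound for differences.

We use the norm $\|v\|_{3,\nu}+\tau^{-C}\|\psi\|_{3,\nu}$, with $C$ so large that the linear
term in $\psi$ in the second equation has operator norm at most $1/4$. If $C_2$ is large,
the right-hand sides define a contraction on a ball of radius $\tau^{-C}\mathfrak r$.
\end{proof}

\section{The cell problem}\label{s:cell}

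A periodic convection cell over an affine flow will be described by a displacement
$U=(U_1,U_2)(\s,\theta)$. Write $\{f,h\}=\d_1f\,\d_2h-\d_2f\,\d_1h$, the derivatives being
in $\theta$. The equations, which are derived in Subsection \ref{ss:stage}, read
\begin{equation}\label{eq:cell}
\left\{\begin{array}{l}
\{\theta_1+U_1,\theta_2+U_2\}=1,\qquad \omega'=\gamma A_2^{-1}\d_1U_2,\\[1ex]
\omega:=A_1^2\{U_1',\theta_1+U_1\}+L^{-2}A_2^{-2}\{U_2',\theta_2+U_2\}.
\end{array}\right.
\end{equation}
Here $\gamma\in\cC^1(I)$ and the positive functions $A_1,A_2\in\cC^3(I)$ are given. We need
estimates which do not deteriorate when $A_1$ and $A_2$ become large.

Set $\mu(\s):=(1-\s)^{1/2}$ and $\phi(\s):=\int_0^\s\mu$. Given $\s_*\in[-L,0]$, set
$$
W(\s):=\min\bigl(1,e^{(\phi(\s)-\phi(\s_*))/2}\bigr),\qquad \bar\mu(\s):=\mu(\min(\s,\s_*)).
$$
For each fixed $k$, we have $\bar\mu^kW\leq L^{O(1)}W^{1/2}$ and
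$\int W^{1/2}\,d\s\leq L^{O(1)}$. We assume that, for a constant $c_0\in\,]0,1/4]$ and
$i=1,2$,
\begin{equation}\label{eq:hypA}
\begin{gathered}
|\gamma(0)|\leq\tau^{99},\qquad|\gamma'+1|\leq10^{-3},\qquad|\log(A_1/A_2)|\leq1,\\
|\log A_i|\leq10^{-3}\ \hbox{ if }\s\leq\s_*,\qquad
\log A_i\geq c_0\bigl(\phi-\phi(\s_*)\bigr)-10^{-3}\ \hbox{ if }\s\geq\s_*.
\end{gathered}
\end{equation}

\begin{lem}\label{l:cell}
There exist vector-valued trigonometric polynomials $U^1,\dots,U^J$ of degree at most $J$,
with coefficients in $\cC^3(I)$, such that $U=\sum_{k\leq J}\lambda^kU^k$ solves
\eqref{eq:cell} modulo $\lambda^{J+1}$. The component $U_i$ is odd in $\theta_i$ and even in
the other variable. Moreover:
\begin{itemize}
\item[(i)] $U^1=s(\s)(\sin\theta_1\cos\theta_2,-\cos\theta_1\sin\theta_2)$, with
$$
s(\s_*)=1,\qquad 0<s\leq CW,\qquad 0<A_1^2s'\leq C\bar\mu W.
$$
For $\s\leq\s_*$ we have $s\leq C_\flat W$, where $C_\flat\geq1$ is universal and does not
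depend on $c_0$.
\item[(ii)] The coefficients satisfy $|U^k|\leq C_JW$ and $A_1^2|(U^k)'|\leq C_J\bar\mu W$.
\item[(iii)] Let $m\in\{1,2,3\}$. If the derivatives of $\log A_1$ and $\log A_2$ of orders
$1,\dots,m-1$ are bounded by $L^{O(1)}$, then $|\d_\s^mU^k|\leq L^{O(1)}W^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
We argue by induction on $k$. At order $k$, the first equation is
$\div U^k=-\sum_{0<i<k}\{U^i_1,U_2^{k-i}\}$. Its right-hand side has mean zero and is even
in both variables. It determines the gradient part of $U^k$, which satisfies (ii) with
$W^2$ in place of $W$. The remaining part is a sum of modes
$$
c(\s)\,(q\sin p\theta_1\cos q\theta_2,\,-p\cos p\theta_1\sin q\theta_2),\qquad1\leq p,q\leq k.
$$
By parity, $\omega$ and $\d_1U_2$ are combinations of the functions
$\sin p\theta_1\sin q\theta_2$. If $\hat\omega$ denotes the corresponding coefficient of
$\omega$ at order $k$, the second equation becomes
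\begin{equation}\label{eq:mode}
\mathfrak mc'=\hat\omega-\beta_1,\qquad \hat\omega'=\gamma A_2^{-1}(p^2c+\beta_2),\qquad
\mathfrak m:=q^2A_1^2+p^2L^{-2}A_2^{-2}.
\end{equation}
The sources come from lower orders and vanish if $k=1$. By the induction hypothesis,
$|\beta_1|\leq C_J\bar\mu W^2$ and $|\beta_2|\leq C_JW^2$. We must find a solution with
$|c|+|\hat\omega|/\bar\mu\leq C_JW$. Let $\s_\flat:=\min(\s_*,-10^3q)$.

\smallbreak
\emph{The region $\s\leq\s_\flat$.} Let $\varpi$ solve the Riccati equation
$\varpi'=p^2\gamma/A_2-\varpi^2/\mathfrak m$, with $\varpi=pq\mu$ at the left end of $I$.
In this region $\gamma/(\mu^2A_2)$ and $\mathfrak m/q^2$ are within $4\cdot10^{-3}$ of $1$.
Hence $(1\pm0.05)pq\mu$ are barriers, and
\begin{equation}\label{eq:ric}
0.9\,(p/q)\,\mu\leq\varpi/\mathfrak m\leq1.1\,(p/q)\,\mu.
\end{equation}
In terms of $Y:=\hat\omega-\varpi c$, System \eqref{eq:mode} is triangular:
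$$
Y'=-\frac\varpi{\mathfrak m}\,Y+\frac{\gamma\beta_2}{A_2}+\frac{\varpi\beta_1}{\mathfrak m},\qquad
c'=\frac\varpi{\mathfrak m}\,c+\frac{Y-\beta_1}{\mathfrak m}\cdotp
$$
If $k=1$, we take $Y=0$ and $c(\s_\flat)=1$. Then
$0<c\leq e^{0.9(\phi-\phi(\s_\flat))}$.

If $k\geq2$, we take $Y=0$ at the left end. As $W'=\mu W/2$ here, we get
$|Y|\leq C_J\mu W^2$. If $p/q\leq3/4$, then $\varpi/\mathfrak m\leq0.83\mu$. We take $c=0$
at the left end and obtain $|c|\leq C_JW^2$. If $p/q>3/4$, then
$\varpi/\mathfrak m\geq0.67\mu$. We take $c(\s_\flat)=0$, integrate backward, and obtain
$|c|\leq C_JW$.

\smallbreak
\emph{The region $\s\geq\s_\flat$.} We continue the solution forward. Let
$\mu_*=\mu(\s_*)$. Here $W\geq1/C_J$ and $|\gamma|\leq C_J\mu_*^2$. Thus
$(c,\hat\omega/\mu_*)$ solves a linear system whose coefficients and sources are bounded by
$C_J\mu_*/A_1$. By concavity of $\mu$, we have
$\phi(\s)-\phi(\s_*)\geq\mu_*(\s-\s_*)/2$ for $\s\geq\s_*$. So \eqref{eq:hypA} gives
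$\int_{\s\geq\s_\flat}\mu_*A_1^{-1}\,d\s\leq C_J$, and Gronwall's lemma yields (ii).

For $k=1$, no constant depends on $J$. Furthermore $\hat\omega(\s_\flat)\geq1$, and both $c$
and $\hat\omega$ increase as long as $\gamma\geq0$. Afterwards $|\gamma|\leq3\tau^{99}$, on
an interval of length at most $3\tau^{99}$, so $\hat\omega$ stays positive. Hence
$s:=c/c(\s_*)$ satisfies (i). The constant $C_\flat$ is universal because $s\leq1$ on
$[\s_\flat,\s_*]$ and $W(\s_\flat)$ has a universal lower bound.

\smallbreak
Finally, \eqref{eq:mode} and the formula for the gradient part express $A_1^2(U^k)'$ as a
polynomial in the $\hat\omega$'s and in the coefficients of $U^i$ and $A_1^2(U^i)'$, $i<k$.
The coefficients of this polynomial are functions of $\log(A_1A_2)$ with bounded
derivatives. Differentiating $m-1$ times and using the equation for $\hat\omega'$ gives
(iii).
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:proof}

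We construct a sequence of exact solutions which share the same function $\vr$. The
following definition is the induction hypothesis.

\begin{defi}\label{d:adm}
A symmetric solution $(\vr,X)$ on $[0,T^+]$, with $T^+=T+\tau^{100}$, is
\emph{$\tau$-admissible with radius $r\in\,]0,1]$} if the following conditions hold.
\begin{itemize}
\item[(A1)] $1/2\leq\vr\leq2$, $\vr(0)=1$, $\vr-1\in H^\infty$ and
$X-y\in\cC^3([0,T^+];H^\infty)$. The functions $\vr$, $\nabla\vr$, $\d_t^k(X-y)$ and
$\d_t^kF$ $(k\leq3)$ extend holomorphically to $|{\rm Im}\,y|<r$, where they are bounded by
$\tau^{-10}$.
\item[(A2)] $t_0/4+\tau\leq T<T^+\leq t_0$, and
$$
g(T)=0,\qquad|\dot g+1|\leq10^{-3}-\tau,\qquad G_0/a_2(T)=\tau^{-3}L^2.
$$
Moreover $|\d_t^k\log a_i|\leq\tau^{-k/12}$ for $k=1,2,3$ and all $i$.
\item[(A3)] $|\Lambda|+\cE\leq\tau^{-1/12}$, $|\Gamma|\leq\tau^{-10}$ and
$\cD\leq C_0-\tau^{1/20}$.
\end{itemize}
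\end{defi}

\subsection{The first term of the sequence}

\begin{lem}\label{l:first}
There exist $\tau_0$-admissible solutions with $\tau_0$ and $\|\vr-1\|_{L^\infty}$
arbitrarily small.
\end{lem}

\begin{proof}
Translate the flow of Lemma \ref{l:hom} in time so that $g$ vanishes at $T=t_0/2$. Fix a
small $\tau$, and set
$$
G_0:=2\tau^{-3}L^2,\qquad
f(\theta_2):=2\sum_{k\geq1}\Bigl(\frac{G_0}{G_0+2}\Bigr)^k\frac{\sin k\theta_2}k\cdotp
$$
Since $1+\d_{\theta_2}f$ is a Poisson kernel, $\d_{\theta_2}f\geq-1$. Also
$\d_{\theta_2}f(0)=G_0$, and $f$ and $\d_{\theta_2}f$ are holomorphic and bounded by $CG_0$
for $|{\rm Im}\,\theta_2|<2\tau^4$. With $k_1=k_2=1$ and $\ell=r_\flat\delta^2$, consider
the lifted configuration
$$
\vr=1+\ell e^{-|z|^2}f(\theta_2),\qquad X=X^\flat(t,r_\flat\delta z).
$$

We let $\delta\to0$, keeping $\tau$ fixed. Then
$\Gamma=a_2^{-1}e^{-|z|^2}\d_{\theta_2}f\,e_2+o(1)$ uniformly, and
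$\ddot X=ge_2+o(1)$ for bounded $z$. Hence $\cE\leq2|g/a_2|+o(1)$ and $\cD\leq C_0-1/2$. So
(H1)--(H3) hold, with $S=0$.

In Proposition \ref{p:corr} we may take $f_2=0$ and $f_1=\cP[e^{-|z|^2}fF^T\ddot X]$. The
field in brackets is $a_2g\,e^{-|z|^2}fe_2+O(\delta)$. As $f$ has a periodic primitive, this
is a $D$-gradient up to $O(\delta)$. Thus $\mathfrak r=O(\delta)$, and we get a lifted
solution with a correction $Z=O(\delta)$.

For its restriction, $g$ has a zero $T_0=T+o(1)$, and $a_2(T_0)=1+o(1)$. Define $\tau_0$ by
$G_0/a_2(T_0)=\tau_0^{-3}\log^2(1/\tau_0)$. Then $\tau/2\leq\tau_0\leq0.9\,\tau$, so
$T_0+\tau_0^{100}\leq T^+$ for small $\delta$. Properties (A1)--(A3) follow, for some
positive radius.
\end{proof}

\subsection{Construction of the sequence}\label{ss:stage}

\begin{prop}\label{p:stage}
Let $(\vr,X)$ be $\tau$-admissible with radius $r$. There exist
$\tilde\tau\in[\tau^{21},\tau^{20}]$ and a $\tilde\tau$-admissible solution
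$(\vr,\tilde X)$, with time $\tilde T$ and radius $\tilde r$, such that
\begin{gather}
|\tilde T-T|\leq\tau^{200},\qquad
\tau^{-1}\leq\log(r/\tilde r)\leq\tau^{-11/10}L^3,\label{eq:s1}\\
\|\tilde X-X\|_{\cC^3([0,T-\tau^{1/10}];H^m)}\leq C(m)\,\tilde r^{-m}\exp(-\tau^{-9/8})
\quad\hbox{for all }m.\label{eq:s2}
\end{gather}
On $[0,\tilde T^+]\times\R^N$ we have $|\d_t^2(\tilde X-X)|\leq r$ and
\begin{equation}\label{eq:s3}
\bigl|(\tilde\Lambda-\tilde\Lambda^T)-(\Lambda-\Lambda^T)\bigr|
\leq\tau^{1/10}L^{O(1)}\,{\bf 1}_{\{t\geq T-\tau L\}}+\tau^{200}.
\end{equation}
\end{prop}

The rest of this subsection is devoted to the proof. We set
$$
\eps:=\tau^{11/10},\quad\delta:=\tau^J,\quad c_0:=10^{-4}/C_\flat,\quad
k_1:=a_1(T)/L,\quad k_2:=a_2(T),
$$
and define $\s_j$ by $\phi(\s_j)=-j\eps/c_0$. By (A1), $\tau^C\leq k_1,k_2\leq\tau^{-10}$.
Vectors and matrices of size two are completed by zeros when $N>2$.

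Starting from $X^{(0)}=X$ and $r_0=r$, we add the cells one at a time. The later cells are
smaller and reach their full size earlier. Given $X^{(j)}$, let
$$
A_1^{(j)}:=\frac{a_1^{(j)}}{a_1(T)},\qquad A_2^{(j)}:=\frac{a_2(T)}{a_2^{(j)}},\qquad
\Delta^{(j)}:=\diag\Bigl(\frac{a_1^{(j)}}{k_1},\frac{a_2^{(j)}}{k_2}\Bigr)
=\diag\Bigl(LA_1^{(j)},\frac1{A_2^{(j)}}\Bigr).
$$
If $A_2^{(j)}\geq\tau^{-58}$ at $t=T$, we stop. Otherwise we apply Lemma \ref{l:cell} with
$\s_*=\s_j$, $A_i=A_i^{(j)}$ and $\gamma=g^{(j)}/\tau$. Call $s_j$ and $W_j$ the
corresponding functions $s$ and $W$, and put
$$
U^{(j)}:=\chi(\s+\tau^{-9/10})\sum_{k=1}^J\bigl(\eps e^{-|z|^2}\bigr)^kU^k,\qquad
H^{(j)}:=\Id+\nabla_\theta U^{(j)},\qquad Z^{(j)}:=\Delta^{(j)}U^{(j)}.
$$
Here $\chi$ is a fixed smooth function, equal to $0$ on $\R_-$ and to $1$ on $[1,\infty[$,
and $U^{(j)}=0$ before $I$. With $\ell_j:=r_j\delta^2$, consider the lifted configuration
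\begin{equation}\label{eq:app}
\bigl(\vr(r_j\delta z),\ X^{(j)}(t,r_j\delta z)+\ell_jZ^{(j)}(t,z,\theta)\bigr).
\end{equation}
We shall correct it by Proposition \ref{p:corr}. The restriction of the result is
$(\vr,X^{(j+1)})$, and $r_{j+1}:=\ell_j\tau^{C_2+11}$.

The \emph{state} of a configuration at a point is the function
$t\mapsto(\Lambda,\Gamma,\ddot X)$ at that point. A \emph{model state of index $j$} is
\begin{equation}\label{eq:model}
\Bigl(\Lambda^{(j)}(t,0)+\Delta\dot HH^{-1}\Delta^{-1},\quad
\tau^{-3}L^2\,\Delta^{-1}H^{-T}e_2,\quad g^{(j)}e_2\Bigr),
\end{equation}
where $\Delta=\Delta^{(j)}$ and $H=H^{(j)}(t,z,\theta)$ for some fixed real $(z,\theta)$.
We prove by induction that the construction is possible, and that the following holds on
$[0,T^+]$.
\begin{itemize}
\item[(P1)] $(\vr,X^{(j)})$ is a symmetric solution. It satisfies (A1) with radius $r_j$ and
with the bound $\tau^{-10}+j\eps\tau^{-72}$.
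\item[(P2)] $\|g^{(j)}-g\|_{\cC^1}\leq j\tau^{300}$ and, for all $i$,
$$
\Bigl\|\log a_i^{(j)}-\log a_i-\sum_{k<j}\log H^{(k)}_{ii}(\cdot,0,0)\Bigr\|_{\cC^3}\leq j\tau^{300}.
$$
The sum is absent if $i\geq3$.
\item[(P3)] For each $y$, one of two cases occurs. Either the state of $X^{(j)}$ at $y$ is
within $j\tau^{300}$ of that of $X$ at $y$, or $|y|\leq r\delta L$ and it is within
$j\tau^{300}$ of a model state of index $k<j$.
\end{itemize}
We also carry the bound $j\eps\leq60L$. It implies that $j\tau^{300}\leq\tau^{298}$ and
$\s_j\geq-CL^{2/3}$.

\subsubsection*{First step: the flow at the center}

Let $\Phi_j:=\eps\sum_{k<j}s_k$ and $S_j:=\Phi_j'\geq0$ on $I$, and let $S_j:=0$ before $I$.
By (A2), $\log a_i$ varies by $o(1)$ on $I$. The terms of order at least two in $\eps$
contribute at most $C_Jj\eps^2=o(1)$ to the sum in (P2). The cut-off $\chi$ acts only where
$W_k\leq\exp(-1/\tau)$. Hence
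\begin{equation}\label{eq:Phi}
\log A_i^{(j)}=\Phi_j+o(1)\quad\hbox{on }I,\quad i=1,2.
\end{equation}
For $\s\leq\s_j$, Lemma \ref{l:cell}(i) gives
$$
\Phi_j\leq C_\flat\eps\sum_{k\geq1}e^{-k\eps/(2c_0)}\leq2C_\flat c_0=2\cdot10^{-4}.
$$
For $\s\geq\s_j$, each $k<j$ with $\s_k\leq\s$ contributes at least $\eps$, so that
$\Phi_j\geq c_0(\phi-\phi(\s_j))-o(1)$. This proves \eqref{eq:hypA}, and Lemma \ref{l:cell}
applies.

At $\s=0$ we have $j\eps\leq\Phi_j\leq Cj\eps$. Consequently $j\eps\leq59L$ as long as we
have not stopped, and we cannot stop before $j\eps\geq1$. As $\Phi_j$ is nondecreasing and
$\Phi_j-\Phi_{j-1}\leq C\eps$, we also have $A_i^{(j)}\leq2\tau^{-58}$.

Next, apply Lemma \ref{l:cell}(iii) and (P2) successively for $m=1,2,3$. At each order only
the bounds of lower order are used, so the constants do not grow with $j$. We obtain, for
$m=1,2,3$,
\begin{equation}\label{eq:der}
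|\d_\s^m\log a_i^{(j)}|\leq L^{O(1)},\qquad
|\d_\s^mU^{(j)}|\leq\eps L^{O(1)}W_j^{1/2}e^{-|z|^2}.
\end{equation}
Differentiating (P2) once, and noting that $j\eps^2/\tau\leq60L\tau^{1/10}$, gives
\begin{equation}\label{eq:center}
\Lambda^{(j)}(t,0)=\Lambda(t,0)+\tau^{-1}S_j\sS+O(\tau^{1/10}L^{O(1)}).
\end{equation}

Finally, since $\mu^3=1-3\phi/2$, Lemma \ref{l:cell}(i) and \eqref{eq:hypA} imply that
$s_k'\leq CL^{1/3}e^{-c_0|\phi-\phi(\s_k)|}$. Summing over $k$, we find $C_1$, independent
of $J$, such that
\begin{equation}\label{eq:S}
S_j\leq C_1L^{1/3},\qquad\hbox{and}\qquad S_j\leq\tau^2\ \hbox{ for }\s\leq-C_1L^{2/3}.
\end{equation}
This is the constant $C_1$ with which we use Section \ref{s:lin}.

\subsubsection*{Second step: verification of {\rm(H1)--(H3)}}

By \eqref{eq:der}, in the strip $|{\rm Im}(z,\theta)|<1$ the time derivatives of $Z^{(j)}$
and $DZ^{(j)}$ up to order three are bounded by $\eps\tau^{-58-10-3}L^{O(1)}$. Together with
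(P1), this gives the upper bounds in (H1) for \eqref{eq:app}.

For $|z|\geq L$, the Gaussian factor is smaller than any power of $\tau$, so the state of
\eqref{eq:app} is that of $X^{(j)}$ at $r_j\delta z$, up to $\tau^{301}$. For $|z|\leq L$,
Cauchy's inequalities allow us to replace $F^{(j)}$, $\dot F^{(j)}$, $\ddot X^{(j)}$ and
$\nabla\vr$ by their values at the origin, with an error at most $\tau^{-C}\delta$. With the
same error we may replace $D$ by $D_\theta$ and discard $\ell_j\ddot Z^{(j)}$. The upper left
block of $F$ then becomes $\Delta H\diag(k_1,k_2)$. As $G_0/k_2=\tau^{-3}L^2$, the state
becomes \eqref{eq:model}. Thus, if $J$ is large, \eqref{eq:app} satisfies $\det F\geq1/2$
and the alternative in (P3), now with $k\leq j$ and an extra error $\tau^{301}$. Its
function $g$ is $g^{(j)}$, since $Z^{(j)}(t,0,0)=0$.

It remains to examine a model state of index $k$. Before $I$ it is the state of $X^{(k)}$ at
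the origin. On $I$, conjugation by $\Delta$ costs a factor $LA_1A_2\leq CLA_1^2$. This is
compensated by the factor $A_1^2$ in Lemma \ref{l:cell}(ii), so that
\begin{equation}\label{eq:m1}
|\Delta\dot HH^{-1}\Delta^{-1}|\leq\tau^{1/10}L^{O(1)}W_k^{1/2}.
\end{equation}
Since $|H-\Id|\leq C_J\eps W_k$, we also have
\begin{equation}\label{eq:m2}
\Gamma_2=\tau^{-3}L^2A_2^{(k)}(1+o(1)),\qquad|\Gamma_1|\leq C_J\tau^{-3}L\,\eps W_k.
\end{equation}
We now use the vanishing of the acceleration, in the form $|g^{(k)}|\leq2\tau\mu^2$. It
gives
\begin{equation}\label{eq:m3}
\cE\leq2|g^{(k)}||\Gamma_1|\leq\tau^{-9/10}L^{O(1)}W_k^{1/2}.
\end{equation}
As $W_k\leq W_j$, the supremum over $k\leq j$ of the right-hand side has an integral in $t$
at most $\tau^{1/10}L^{O(1)}$.

We have $|\Gamma|\leq\tau^{-62}$ and $|\ddot X|\leq2\tau^{-10}$ at all points. So the errors
in (P2) and (P3) change $\cE$ by at most $\tau^{200}$. Combining (A3) with \eqref{eq:center}
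and \eqref{eq:m1}--\eqref{eq:m3}, we get
\begin{equation}\label{eq:all}
\cD\leq C_0-\tfrac12\tau^{1/20},\qquad\cE\leq\tau^{-1},\qquad|\Lambda|\leq\tau^{-1}L,\qquad
|\Gamma|\leq\tau^{-62}.
\end{equation}
This proves (H2). For (H3) we take $S=0$ in the first case of (P3), and
$S=S_k{\bf 1}_{\{\s\geq-C_1L^{2/3}\}}$ in the second. The required bounds are then given by
(A3), \eqref{eq:center}, \eqref{eq:S}, \eqref{eq:m1} and \eqref{eq:m2}.

\subsubsection*{Third step: the residual}

Since $X^{(j)}$ is a solution, \eqref{eq:pert} shows that we may take
$f_1=\cP V_1(Z^{(j)})$ and $f_2=\cQ V_2(Z^{(j)})$, where $V_1$ and $V_2$ have the
coefficients of $X^{(j)}$. We drop the index $j$. Let $V_1^0$ and $V_2^0$ be the fields
obtained by replacing $D$ with $D_\theta$, and $\vr$, $F$, $B$ with their values at the
origin, namely $1$, $\diag(a_i)$ and $\diag(\ddot a_i)+gG_0\,e_2\otimes e_2$. Only their
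first two components are nonzero, and they are odd under $\theta\mapsto-\theta$.

We have $D_\theta\cdot V_2^0=\det H-1$. Next, using
$\Delta_i\d_t^2(\Delta_iU_i)=\d_t(\Delta_i^2\dot U_i)+\Delta_i\ddot\Delta_iU_i$, we compute
$$
\sum_{i=1}^2(V_1^0)_i\frac{d\theta_i}{k_i}
=\sum_{i=1}^2\Bigl(\d_t(\Delta_i^2\dot U_i)\,d(\theta_i+U_i)+\Delta_i\ddot\Delta_iU_i\,dU_i\Bigr)
-\frac{gG_0}{k_2}\,\Delta_2U_2\,d\theta_2.
$$
The exterior derivative of this form on $\T^2$ is
$$
\tau^{-2}L^2\bigl(\omega'-\gamma A_2^{-1}\d_1U_2\bigr)\,d\theta_1\wedge d\theta_2.
$$
We recognize System \eqref{eq:cell}.

The fields $V_i^0$ are polynomials in $\lambda=\eps e^{-|z|^2}$. Where $\chi=1$, their terms
of degree at most $J$ are therefore $D_\theta$-curl free for $i=1$, and
$D_\theta$-divergence free for $i=2$. They have mean zero, being odd. So they are of the
form $D_\theta\pi_1$ and $D_\theta^\perp\pi_2$, where $\pi_1,\pi_2$ are trigonometric
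polynomials and $\perp$ is the rotation in the first two coordinates. Since
$\cP D\pi_1=0$ and $\cQ(-D_2\pi_2,D_1\pi_2,0,\dots,0)=0$, their projections carry a factor
$\delta$.

So do the differences $V_i-V_i^0$, because freezing a coefficient produces an error
$\tau^{-C}\delta|z|$ and all terms have Gaussian decay. The terms of degree larger than $J$
carry a factor $\eps^{J+1}$. Where $\chi\neq1$, we simply use
$W_j^{1/2}\leq\delta W_j^{1/4}$. In view of \eqref{eq:der}, all the Sobolev norms entering
$\mathfrak r$ vanish before $I$ and are bounded on $I$ by
$$
L^{O(1)}\,\tau^{-C}(\delta+\eps^{J+1})\,W_j^{1/4}.
$$
The exponent $C$ does not depend on $J$, because the bounds of Lemma \ref{l:cell} contain no
power of $\tau$.

We have $\log(1/W_j)\geq d^{3/2}/C-CL$. By Young's inequality, $L^{1/6}d^{5/4}$ is at most an
arbitrarily small multiple of $d^{3/2}$ plus a multiple of $L$. Hence \eqref{eq:w} gives
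$W_j^{1/4}\leq\tau^{-C}w$, and we conclude that
$$
\mathfrak r\leq\tau^{J-C}.
$$

\subsubsection*{Fourth step: end of the induction}

We now fix $J$ large. Proposition \ref{p:corr} provides a correction $Z$ with
$\|Z\|_{3,\tau^{C_2}}\leq\tau^{J-C}$. Its effect on the state, on $g$ in $\cC^1$ and on
$\log a_i$ in $\cC^3$ is at most $\tau^{301}$. At $(z,\theta)=0$, the diagonal entries of the
matrix $F$ of \eqref{eq:app} are exactly $a_i^{(j)}H^{(j)}_{ii}$ for $i\leq2$, and
$a_i^{(j)}$ for $i\geq3$. With the second step, this proves (P2) and (P3) at rank $j+1$.

The restriction maps the strip $|{\rm Im}\,y|<r_{j+1}$ into the strip where $Z$ is
controlled. Moreover, the $L^2$ norm of the restriction of a function is bounded by its
$H^2(\R^N\times\T^2)$ norm, by Sobolev embedding in $\theta$. This gives (P1). Before $I$ we
have $Z^{(j)}=0$ and $w=w_-$, so Cauchy's inequalities yield
\begin{equation}\label{eq:incr}
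\|X^{(j+1)}-X^{(j)}\|_{\cC^3([0,T-\tau^{1/10}];H^m)}\leq C(m)\,r_{j+1}^{-m}\,\tau^{300}w_-.
\end{equation}
On the whole interval we have
$|\d_t^2(X^{(j+1)}-X^{(j)})|\leq\ell_j\tau^{-72}\leq r\tau^{300}$.

\subsubsection*{Last step: admissibility}

Let $j$ be the index at which we stop, so that $1\leq j\eps\leq60L$. Set
$\tilde X=X^{(j)}$ and $\tilde r=r_j$. By (P2), $g^{(j)}$ has a zero $\tilde T$ with
$|\tilde T-T|\leq2\tau^{298}$. As $\log(r/\tilde r)=j(2J+C_2+11)L$, we get \eqref{eq:s1}.

Define $\tilde\tau$ by $\tilde\tau^{-3}\log^2(1/\tilde\tau)=G_0/a_2^{(j)}(\tilde T)$. The
right-hand side equals $\tau^{-61}L^2(1+o(1))$. Hence
$\tau^{21}\leq\tilde\tau\leq\tau^{20}$ and $\tilde T^+<T^+$. Estimates \eqref{eq:all} follow
from (P2) and (P3), so they hold for $\tilde X$. Since
$$
\tilde\tau^{-10}\geq\tau^{-200},\qquad\tilde\tau^{-1/12}\geq\tau^{-5/3},\qquad
\tilde\tau^{1/20}\leq\tau,
$$
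Properties (A1)--(A3) for $\tilde X$ follow from (P1), (P2), \eqref{eq:der} and
\eqref{eq:all}.

Summing the estimates of the fourth step gives \eqref{eq:s2} and the bound on the
acceleration. Inequality \eqref{eq:s3} is clear in the first case of (P3). In the second
case, $|y|\leq r\delta L$ and $\Lambda(t,0)$ is diagonal, so
$|\Lambda-\Lambda^T|\leq\tau^{J-C}$ at $y$. On the other hand,
$\tilde\Lambda-\tilde\Lambda^T$ is controlled by \eqref{eq:m1}, up to $2\tau^{298}$. As $W_j$
is smaller than any power of $\tau$ for $\s\leq-L$, we obtain \eqref{eq:s3}. Proposition
\ref{p:stage} is proved.\qed

\subsection{Convergence of the sequence}

Starting from Lemma \ref{l:first}, with $\|\vr-1\|_{L^\infty}\leq\eta$, we iterate
Proposition \ref{p:stage}. We get $\tau_n$-admissible solutions $(\vr,X_n)$, whose times and
radii we now denote by $T_n$ and $r_n$. Put $L_n=\log(1/\tau_n)$. The times $T_n^+$ decrease
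to some $T^*\in[t_0/4,t_0]$, and the times $T_n^-:=T_n-\tau_n^{1/10}$ increase to $T^*$. By
\eqref{eq:s1},
\begin{equation}\label{eq:rn}
\log(1/r_{n+1})\leq2\tau_n^{-11/10}L_n^3\qquad\hbox{for large }n.
\end{equation}
Since $11/10<9/8$, Inequality \eqref{eq:s2} implies that, for each $m$ and for large $n$,
\begin{equation}\label{eq:cauchy}
\|X_{n+1}-X_n\|_{\cC^3([0,T_n^-];H^m)}\leq\exp(-1/\tau_n).
\end{equation}
Thus $X_n-y$ converges in $\cC^3([0,T'];H^m)$ for all $m$ and all $T'<T^*$. The limit $X$
satisfies \eqref{eq:L}, and \eqref{eq:eul} defines a smooth solution of \eqref{eq:E} on
$[0,T^*[$.

The bound $\cD\leq C_0$ passes to the limit. It bounds all the entries of $\nabla u$ but
$\d_1u_1$ and $\d_2u_2$. By \eqref{eq:split}, it also gives
$$
\sup_{t<T^*}\|\Omega(t)\|_{L^\infty}+\int_0^{T^*}\|\nabla\rho\wedge\nabla\Pi\|_{L^\infty}\,dt\leq CC_0.
$$
By (A2) and \eqref{eq:cauchy}, the limit satisfies
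$a_2(T_n^-)=G_0\tau_n^3L_n^{-2}(1+o(1))$. Moreover $\dot a_2/a_2\leq C_0$, because
$\cD\leq C_0$. Hence $a_2(t)\to0$, that is,
$$
|\nabla\rho(t,X(t,0))|=G_0/a_2(t)\longrightarrow\infty\qquad\hbox{as }t\to T^*.
$$

Finally, we replace the solution by $(\rho,T^*u,(T^*)^2\nabla\Pi)(T^*t,x)$. The blow-up time
becomes $1$, and both quantities in \eqref{eq:main} are at most $CC_0t_0\leq\eta$. This
completes the proof of Theorem \ref{th:main}.\qed

\section{Remarks on the continuation criteria}\label{s:cont}

\subsection{Proof of Theorem \ref{th:reg}}

We work with the solution on $[0,T^*[$, before the last rescaling. The energy is conserved
and $\Omega$ is bounded, so $u(t)$ is bounded in $B^1_{\infty,\infty}$ and is uniformly
log-Lipschitz. The flow between two times $T'<t<T^*$ and its inverse are therefore H\"older
continuous at distances less than one, with an exponent that tends to $1$ as $T'\to T^*$
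(see \cite[Chap. 3]{BCD}). As the flow is smooth on $[0,T']$, the maps $X(t)^{-1}$ are
uniformly $\alpha$-H\"older at such distances, for every $\alpha<1$. It is thus enough to
prove the estimates in the variable~$y$.

The function $\vr$ is Lipschitz. By Proposition \ref{p:stage}, for $n\geq1$,
$$
|\ddot X_{n+1}-\ddot X_n|\leq r_n\leq\exp(-1/\tau_{n-1}),\qquad
|\nabla(\ddot X_{n+1}-\ddot X_n)|\leq2\tau_{n+1}^{-10}\leq\tau_{n-1}^{-C}.
$$
By interpolation, these increments are summable in $L^\infty([0,T^*[;C^{0,\alpha})$ for every
$\alpha<1$. Since $\nabla\Pi\circ X=-\vr\ddot X$, the first item follows.

For the vorticity we use an elementary fact. If $|f|\leq a$ and $|\nabla f|\leq e^M$, with
$M\geq1$ and $a\geq e^{-M}$, then $[f]_\beta\leq CaM^\beta$ for $\beta\leq1$. To see this,
treat separately the distances larger and smaller than $e^{-3M}$. We apply it to
$$
f_n:=(\Lambda_{n+1}-\Lambda_{n+1}^T)-(\Lambda_n-\Lambda_n^T),
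$$
taking for $a$ the right-hand side of \eqref{eq:s3}. By (A1), Cauchy's inequalities and
\eqref{eq:rn}, we may take $M=\tau_n^{-11/10}L_n^4$ for large $n$. Since
$T^*\leq T_n+\tau_n^{100}$, we get
$$
\sup_{t<T^*}[f_n]_\beta\leq\tau_n^{(1-11\beta)/10}L_n^{O(1)},\qquad
\int_0^{T^*}[f_n]_\beta\,dt\leq\tau_n^{11(1-\beta)/10}L_n^{O(1)}.
$$
The first bound is summable for $\beta<1/11$, and the second for $\beta<1$.\qed

\subsection{Proof of Corollary \ref{c:sharp}}

Let $(\Delta_j)_{j\geq-1}$ now denote the Littlewood--Paley blocks. For $j\geq0$ their
kernels have mean zero, whence
$$
\|\Delta_j\Omega\|_{L^\infty}\leq C_\beta(1+j)^{-\beta}[\Omega]_\beta.
$$
If $r>1$, we choose $\beta\in\,]1/r,1[$. The solution of Theorems \ref{th:main} and
\ref{th:reg} then has its vorticity in $L^1([0,1[;L^\infty\cap B^0_{\infty,r})$, and it blows
up. The same solution gives the negative statement for $\beta<1$.

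Conversely, the Biot--Savart law and Bernstein's inequalities give
$$
\|\nabla u\|_{L^\infty}\leq C\Bigl(\|u\|_{L^2}+\sum_{j\geq0}\|\Delta_j\Omega\|_{L^\infty}\Bigr).
$$
So the conditions with $r=1$ or with $\beta>1$ imply \eqref{eq:BLS}, and the solution
continues.\qed

\subsection{On the criterion with vorticity and pressure}

Let us come back to Remark \ref{r:DF}. For $1<s<2$ and $\alpha\in\,]s-1,1[$, the space
$C^{0,\alpha}$ is embedded in $B^{s-1}_{\infty,r}$. Our solution therefore satisfies
$$
\sup_{t<1}\bigl(\|\Omega(t)\|_{L^\infty}+\|\nabla\Pi(t)\|_{B^{s-1}_{\infty,r}}\bigr)<\infty,
$$
and it cannot be continued in $B^s_{\infty,r}$, since $\nabla\rho$ is unbounded.

In \cite{DF}, the passage from $\nabla u$ to $\Omega$ is attributed to the logarithmic
interpolation inequality. However, the Gronwall factor in the estimate of the
$B^s_{\infty,r}$ norm contains $\|\nabla(1/\rho)\|_{L^\infty}$ as well as
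$\|\nabla u\|_{L^\infty}$. The former is controlled only by
$\exp\int\|\nabla u\|_{L^\infty}\,dt$. This is harmless under \eqref{eq:DF}. After
logarithmic interpolation, it becomes a positive power of the norm being estimated, and the
inequality no longer closes.

\end{document}
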